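\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\tw}{\mathsf{tw}}
\DeclareMathOperator{\pw}{\mathsf{pw}}
\DeclareMathOperator{\wid}{\mathsf{wd}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\mc}{\mathcal}

\newcounter{claimno}
\newcommand{\claim}[1]{\par\addvspace{0.5\baselineskip}\refstepcounter{claimno}%
\noindent(\theclaimno)\ {\em #1}\par\addvspace{0.3\baselineskip}}

\title{Minimal classes and layered wheels for treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
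Cocks conjectured that the complete graphs and the complete bipartite graphs give the only minimal hereditary classes of unbounded treewidth. We prove this conjecture, and then prove a grid-type theorem for induced subgraphs: every graph of large enough treewidth contains a complete graph, a complete bipartite graph, a subdivided wall or its line graph, a constellation, or a layered wheel whose layers run in parallel and whose small subgraphs have bounded treewidth. We also show that graphs of large treewidth with no $K_{s,m}$ subgraph have $(s+2)$-degenerate induced subgraphs of large treewidth. This answers a question of Alecu, Bonnet, Bureo Villafana and Trotignon about graphs of girth at least five.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the first main result}
Throughout, $\NN=\{1,2,\ldots\}$ and $[n]=\{1,\ldots,n\}$. Graphs are finite and simple, and undefined terms are as in \cite{diestel}. The treewidth and the pathwidth of $G$ are $\tw(G)$ and $\pw(G)$. A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$. A class of graphs is \emph{hereditary} if it contains all induced subgraphs of its members, and \emph{weakly sparse} if, for some $t$, none of its members has a subgraph isomorphic to $K_{t,t}$. The \emph{$t$-wall} is the $t$-by-$t$ hexagonal grid.

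For subgraphs, large treewidth has a single cause.

\begin{theorem}[Robertson and Seymour \cite{RS}]\label{thm:grid}
For every $t\in\NN$, every graph of sufficiently large treewidth has a subgraph isomorphic to a subdivision of the $t$-wall.
\end{theorem}

Much effort has gone into finding a counterpart of Theorem~\ref{thm:grid} for induced subgraphs. One is known for graphs that exclude a minor \cite{AAKST} and for graphs of bounded degree \cite{korhonen}, and Chudnovsky, Hajebi and Spirkl \cite{tw18} solved the corresponding problem for pathwidth. For treewidth in general, the difficulty comes from the \emph{layered wheels} of Sintiari and Trotignon \cite{ST}. Variants of their construction have refuted a series of proposed answers \cite{ABBT,CFHSW,CT}, most broadly through the following result.

\begin{theorem}[Alecu, Bonnet, Bureo Villafana, Trotignon \cite{ABBT}]\label{thm:ABBT}
For every $t\in\NN$, there is a weakly sparse hereditary class of unbounded treewidth in which, for every graph $H$ of treewidth at most $t$, the $H$-free graphs have bounded treewidth.
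\end{theorem}

So every graph is indispensable for large treewidth in some class. It is natural to ask whether a class can have \emph{all} of its members indispensable. A hereditary class of unbounded treewidth is \emph{minimal} if each of its proper hereditary subclasses has bounded treewidth. The complete graphs form a minimal class, and so do the induced subgraphs of complete bipartite graphs.

\begin{conjecture}[Cocks {\cite[Conjecture~1.5]{cocks}}; see also \cite{ABBT,hajebi}]\label{conj:cocks}
There is no other minimal hereditary class of unbounded treewidth.
\end{conjecture}

Cocks \cite{cocks} verified this for classes of bounded degree, for classes that exclude a minor, and for certain classes built from paths and stars. Hajebi \cite{hajebi} proved the analog for pathwidth and left the treewidth case open. Our first result settles it.

\begin{theorem}\label{thm:cocks}
Every weakly sparse hereditary class $\mc G$ of unbounded treewidth has a non-complete member $H$ such that the $H$-free graphs in $\mc G$ have unbounded treewidth.
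\end{theorem}

By Ramsey's theorem, a hereditary class that omits some complete graph and some complete bipartite graph is weakly sparse, so Conjecture~\ref{conj:cocks} follows. The formulation in \cite[Conjecture~1.10]{hajebi} follows by applying Theorem~\ref{thm:cocks} to the $K_t$-free members of a class. Treewidth and clique-width are bounded in the same weakly sparse classes \cite{GW}, and so no minimal hereditary class of unbounded clique-width is weakly sparse either.

\subsection{The stronger results and what follows from them}
Let $\prec$ be a linear order on the vertices of a graph $G$, and let $r\in\NN$. An \emph{$r$-witness from $v$ to $u$}, where $u\prec v$, is a path of length at most $r$ from $v$ to $u$ whose internal vertices all come after $v$. Let $S_r(v)$ be the set of all $u\prec v$ to which there is an $r$-witness from $v$. The \emph{$r$-width} $\wid_r(G)$ is the minimum of $\max_v|S_r(v)|$ over all linear orders; thus $\wid_r(G)+1$ is the strong $r$-coloring number of \cite{KY}.

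The $1$-width is the degeneracy. If $G$ has at most $r$ vertices, then $\wid_r(G)=\tw(G)$, by the description of treewidth through elimination orders. Since $r$-width does not increase on taking subgraphs, \emph{every subgraph of $G$ on at most $r$ vertices has treewidth at most $\wid_r(G)$.} The point of the next theorem is that $k$ does not depend on $r$.

\begin{theorem}\label{thm:local}
For every weakly sparse hereditary class $\mc G$ of unbounded treewidth, there exists $k\in\NN$ such that for every $r\in\NN$, the graphs $G\in\mc G$ with $\wid_r(G)\le k$ have unbounded treewidth.
\end{theorem}

Theorem~\ref{thm:cocks} is immediate from this. Choose a non-complete $H\in\mc G$ with $\tw(H)>k$ and let $r=|V(H)|$; then every graph of $r$-width at most $k$ is $H$-free. By Theorem~\ref{thm:ABBT}, the constant $k$ has to depend on the class.

Our main result describes the unavoidable induced subgraphs themselves. It involves two families besides the classical ones. The first comes from \cite{tw16}. A \emph{$(t,t)$-constellation} is a graph whose vertex set is partitioned into a stable set $A$ of size $t$ and $t$ induced paths, where no edge joins two of the paths and every vertex of $A$ has a neighbor in every path. It is \emph{$d$-ample} if the vertices of $A$ are pairwise at distance at least $d+2$.

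For the second, say that pairwise disjoint induced paths $L_1,\ldots,L_n$ in a graph $G$ are \emph{parallel} if there is a closed real interval $J$, and a closed interval $I(v)\subseteq J$ of positive length for each vertex $v$ of these paths, such that:
\begin{itemize}
\item as $v$ runs through $L_i$ from one end to the other, the intervals $I(v)$ cover $J$ from left to right, each starting where the previous one ends; and
\item $I(u)\cap I(v)\ne\varnothing$ whenever $u$ and $v$ are adjacent in $G$.
\end{itemize}
We call $I$ a \emph{schedule}. An \emph{$n$-layered wheel} is a graph whose vertex set is partitioned into parallel paths $L_1,\ldots,L_n$ (the \emph{layers}), with a schedule $I$ and pairwise disjoint intervals $J_1,\ldots,J_{2^n-1}$, numbered from left to right, such that:
\begin{itemize}
\item for every $i\in[n]$ and every odd multiple $x<2^n$ of $2^{n-i}$, there are vertices $w_i\in V(L_i),\ldots,w_n\in V(L_n)$ whose intervals lie in $J_x$, with $w_i$ adjacent to each of $w_{i+1},\ldots,w_n$.
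\end{itemize}
Up to the lengths of subpaths of the layers, the edges required here form exactly the layered wheel of Chudnovsky, Fischer, Hajebi, Spirkl and Walczak \cite{CFHSW}. Any further edges have to respect the schedule. The layers give a $K_n$ minor, and every point lies in at most two intervals from each layer. So an $n$-layered wheel has treewidth at least $n-1$ and pathwidth at most $2n-1$.

\begin{theorem}\label{thm:main}
For every $t\in\NN$ there exists $k\in\NN$ such that for all $n,r\in\NN$, every graph of sufficiently large treewidth has an induced subgraph that is one of the following:
\begin{enumerate}[{\rm(a)}]
\item $K_t$ or $K_{t,t}$;
\item a subdivision of the $t$-wall, or the line graph of such a subdivision;
\item a $t$-ample $(t,t)$-constellation;
\item an $n$-layered wheel of $r$-width at most $k$.
\end{enumerate}
\end{theorem}

All of these graphs have large treewidth when $t$ and $n$ are large, so Theorem~\ref{thm:main} characterizes the hereditary classes of bounded treewidth. The closest earlier result is due to Chudnovsky, Hajebi and Spirkl \cite{tw16}. In place of (d), it gives a complete minor model whose branch sets are induced paths, with no control over the edges between the paths. The study of that case is identified in \cite{CFHSW} as the remaining step toward an induced analog of Theorem~\ref{thm:grid}.

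Outcome (d) restricts the additional edges in two ways, but it does not determine them, and we do not claim that every graph in (d) avoids the other outcomes. Some freedom of this kind is unavoidable, both by Theorem~\ref{thm:ABBT} and by the first part of the next corollary. That part rules out a countable list of obstruction classes, even inside one weakly sparse class.

\begin{corollary}\label{cor:subclasses}
Let $\mc G$ be a weakly sparse hereditary class of unbounded treewidth.
\begin{enumerate}[{\rm(a)}]
\item There are $2^{\aleph_0}$ hereditary subclasses of $\mc G$ of unbounded treewidth, every two of which intersect in a class of bounded treewidth.
\item There exists $k$ such that for every nondecreasing unbounded $f:\NN\to\NN$, some hereditary subclass of $\mc G$ has unbounded treewidth and satisfies $\tw(H)\le k+f(|V(H)|)$ for all of its members $H$.
\end{enumerate}
\end{corollary}

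\begin{proof}
Let $k$ be as in Theorem~\ref{thm:local}. Deleting a vertex lowers treewidth by at most one. So for all $j,r_j\in\NN$ there exists $G_j\in\mc G$ with $\tw(G_j)=j$ and $\wid_{r_j}(G_j)\le k$. For $S\subseteq\NN$, let $\mc G_S$ consist of the induced subgraphs of the graphs $G_j$ with $j\in S$.

For (a), choose these graphs in turn, with $r_j\ge|V(G_i)|$ for all $i<j$. A common induced subgraph of two of them has treewidth at most $k$. Hence $\mc G_S\cap\mc G_{S'}$ has bounded treewidth whenever $S\cap S'$ is finite, and there are $2^{\aleph_0}$ infinite subsets of $\NN$ with pairwise finite intersections.

For (b), choose $r_j$ with $f(r_j)\ge j$ and take $\mc G_{\NN}$. An induced subgraph $H$ of $G_j$ has treewidth at most $k$ if $|V(H)|\le r_j$, and at most $j\le f(|V(H)|)$ otherwise.
\end{proof}

In each outcome of Theorem~\ref{thm:main}, treewidth and pathwidth are both of order $t$, or both of order $n$. This gives:

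\begin{corollary}
There exists $c\in\NN$ such that for every $n\in\NN$, every graph of sufficiently large treewidth has an induced subgraph $H$ with $n\le\tw(H)\le\pw(H)\le cn$.
\end{corollary}

Lastly, Hajebi \cite{chordal} conjectured that in every weakly sparse hereditary class of unbounded treewidth, the $2$-degenerate graphs have unbounded treewidth. Chudnovsky and Trotignon \cite{CT} disproved this, even with any other constant in place of $2$. Bonnet \cite{bonnet} showed that the \emph{average} degree can nevertheless be brought down to $2+\varepsilon$. We show that the degeneracy is governed by the smaller side of the excluded complete bipartite graph.

\begin{theorem}\label{thm:degenerate}
Let $s,m\in\NN$ and let $\mc G$ be a hereditary class of unbounded treewidth in which no graph has a subgraph isomorphic to $K_{s,m}$. Then the $(s+2)$-degenerate graphs in $\mc G$ have unbounded treewidth.
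\end{theorem}

Problem~2 of \cite{ABBT} asks whether one fixed graph $H$ can be avoided, keeping the treewidth unbounded, in every hereditary class of girth at least five and unbounded treewidth. Taking $s=m=2$ shows that it can: every $H$ of minimum degree at least five works, and there are such graphs of girth five.

Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:steps} states three intermediate theorems and derives Theorems~\ref{thm:local} and \ref{thm:main} from them. These three are proved in Sections~\ref{sec:local}, \ref{sec:hubs} and \ref{sec:wheel}, and Section~\ref{sec:local} also contains the proof of Theorem~\ref{thm:degenerate}. The proof of Conjecture~\ref{conj:cocks} does not use the last two sections.

\section{Preliminaries}\label{sec:prelim}

Paths need not be induced unless we say so. An \emph{$A$--$B$ path} is a path with one end in $A$ and the other in $B$; it may be a single vertex. A set of vertices is \emph{connected} if it is nonempty and induces a connected subgraph. Two sets of vertices, or two subgraphs, are \emph{anticomplete} if they are disjoint and no edge joins them; otherwise they \emph{touch}. A \emph{$K_N$-model} is a family of $N$ pairwise disjoint connected sets that pairwise touch.

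An \emph{induced minor} is obtained by deleting vertices and contracting edges. Thus $K_{\sigma,\sigma}$ is an induced minor of $G$ if and only if there are $2\sigma$ pairwise disjoint connected sets, split into two families of $\sigma$ pairwise anticomplete sets, such that every set in one family touches every set in the other. A graph is \emph{$(\sigma,t)$-thin} if it is $K_t$-free and has no induced minor isomorphic to $K_{\sigma,\sigma}$.

We use Ramsey's theorem in the following form.

\begin{theorem}[Ramsey; see {\cite[Section~4]{hajebi}}]\label{thm:ramsey}
For all $\alpha,t\in\NN$, a $K_t$-free graph with at least $t^{\alpha-1}$ vertices contains a stable set of size $\alpha$.
\end{theorem}

Given a linear order $\prec$ on $V(G)$, let $W_r(v)$ be the set of all vertices $u$ for which there is a path of length at most $r$ from $v$ to $u$ with no vertex before $u$ in the order. In particular, $v\in W_r(v)$ and $S_r(v)\subseteq W_r(v)$. If $X$ is an induced subgraph of $G$, then $S^X_r(v)$ denotes the set $S_r(v)$ computed in $X$ with the inherited order. The following facts are standard \cite{KY}.

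\begin{observation}\label{obs:orders}
Fix a linear order on $V(G)$.
\begin{enumerate}[{\rm(a)}]
\item If $|S_r(v)|\le k$ for all $v$, then $|W_r(v)|\le(k+1)^r$ for all $v$.
\item If $|W_r(v)|\le c$ for all $v$, then there is a map $\varphi:V(G)\to[c]$ such that $\varphi(u)\ne\varphi(v)$ whenever $u\in W_r(v)\setminus\{v\}$.
\end{enumerate}
\end{observation}

For (a), cut a path at its successive minima; for (b), color greedily along the order.

A $(\sigma,t)$-thin graph has no induced subdivision of $K_{\sigma,\sigma}$, and by Theorem~\ref{thm:ramsey} it has no $K_{\tau,\tau}$ subgraph for $\tau=t^{\sigma-1}$. Dvo\v r\'ak \cite[Theorem~4]{dvorak} proved that the graphs with these two properties form a class of bounded expansion. Zhu \cite{zhu} proved that such classes have bounded weak coloring numbers. Together, these results say:

\begin{theorem}[Dvo\v r\'ak \cite{dvorak}; Zhu \cite{zhu}]\label{thm:wcol}
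For all $\sigma,t,r\in\NN$ there exists $c\in\NN$ such that every $(\sigma,t)$-thin graph has a linear order in which $|W_r(v)|\le c$ for every vertex $v$.
\end{theorem}

We also need two cases in which large treewidth forces a wall as an induced minor.

\begin{theorem}[Korhonen \cite{korhonen}; Fomin, Golovach, Thilikos \cite{FGT}, see also \cite{AAKST}]\label{thm:inducedwall}
Let $\mc G$ be a class of unbounded treewidth that either has bounded maximum degree or excludes some complete graph as a minor. Then every wall is an induced minor of some graph in $\mc G$.
\end{theorem}

\section{Three steps, and the known results that join them}\label{sec:steps}

The first step bounds the $r$-width.

\begin{theorem}\label{thm:step1}
Let $\sigma,t,r\in\NN$ and let $\mc G$ be a hereditary class of $(\sigma,t)$-thin graphs of unbounded treewidth. Then the graphs $G\in\mc G$ with $\wid_r(G)\le t^{\sigma-1}+2$ have unbounded treewidth.
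\end{theorem}

A hereditary class is \emph{exceptional} if it has unbounded treewidth and, for some $h,\sigma,t\in\NN$, all of its members are $(\sigma,t)$-thin and have no induced minor isomorphic to the $h$-wall. For $d\in\NN$, a class is \emph{$d$-centered} if there exists $N\in\NN$ such that, in every $K_N$-model in a graph from the class, some vertex of one of the sets has neighbors in at least $d$ of the other sets. A class is \emph{centered} if it is $d$-centered for all $d$. The other two steps are:

\begin{theorem}\label{thm:step2}
Every exceptional class has a centered exceptional subclass.
\end{theorem}

\begin{theorem}\label{thm:step3}
Every centered exceptional class contains an $n$-layered wheel for every $n\in\NN$.
\end{theorem}

To reach thin graphs, we use two results from the literature.

\begin{lemma}[Aboulker, Adler, Kim, Sintiari, Trotignon {\cite[Lemma~3.6]{AAKST}}]\label{lem:AAKST}
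For every $t\in\NN$ there exists $h\in\NN$ such that every graph with the $h$-wall as an induced minor has an induced subgraph that is a subdivision of the $t$-wall or the line graph of such a subdivision.
\end{lemma}

\begin{theorem}[Chudnovsky, Hajebi, Spirkl \cite{tw16}; see {\cite[Corollary~3.8]{hajebi}}]\label{thm:CHS}
For all $h,t\in\NN$ there exists $\sigma\in\NN$ such that every graph with $K_{\sigma,\sigma}$ as an induced minor has the $h$-wall as an induced minor, or has an induced subgraph that is $K_{t,t}$ or a $t$-ample $(t,t)$-constellation.
\end{theorem}

Combining them, we obtain:

\begin{corollary}\label{cor:thin}
For every $t\in\NN$ there exist $h,\sigma\in\NN$ such that every graph with no induced subgraph as in Theorem~\ref{thm:main}{\rm(a)--(c)} is $(\sigma,t)$-thin and has no induced minor isomorphic to the $h$-wall.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:local}, assuming Theorem~\ref{thm:step1}]
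Suppose first that, for infinitely many $t$, the class $\mc G$ contains a graph as in Theorem~\ref{thm:main}(b). These graphs are planar, and planar graphs are $(3,5)$-thin. So we may apply Theorem~\ref{thm:step1} to the planar members of $\mc G$.

Suppose next that $\mc G$ contains a $t$-ample $(t,t)$-constellation for infinitely many $t$. Such a graph has a $K_{t,t}$ minor, and hence treewidth at least $t$. We show that its $r$-width is at most $2$ when $t\ge r$, so that $k=2$ works. List the stable set $A$ first, followed by the paths one at a time, each from one end to the other. For $v\in A$, the set $S_r(v)$ is empty. For $v\notin A$, each member of $S_r(v)$ is either the predecessor of $v$ on its path, or a vertex of $A$ with a neighbor among $v$ and the next $r-1$ vertices of the path. There is at most one vertex of the latter kind, because two would be at distance at most $r+1$.

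Otherwise, since $\mc G$ is weakly sparse, there exists $t$ for which $\mc G$ contains none of the graphs in Theorem~\ref{thm:main}(a)--(c). By Corollary~\ref{cor:thin}, we may apply Theorem~\ref{thm:step1} to $\mc G$ itself.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorems~\ref{thm:step1}, \ref{thm:step2} and \ref{thm:step3}]
Take $h,\sigma$ from Corollary~\ref{cor:thin}, and let $k=t^{\sigma-1}+2$. Given $n$ and $r$, let $\mc G$ be the hereditary class of all graphs with no induced subgraph as in (a)--(d). Suppose that $\mc G$ has unbounded treewidth; then it is exceptional. By Theorem~\ref{thm:step1}, its members of $r$-width at most $k$ also form an exceptional class. By Theorems~\ref{thm:step2} and \ref{thm:step3}, that class contains an $n$-layered wheel. This is a member of $\mc G$ as in (d), a contradiction.
\end{proof}

\section{Treewidth versus $r$-width}\label{sec:local}

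We will thin out a graph in a bounded number of rounds. Each round contracts some disjoint connected sets, finds a subcubic subgraph of large treewidth, and undoes the contractions. This device is due to Korhonen \cite{korhonen}, who applied it to balls in graphs of bounded degree. Our degrees are unbounded, and the work lies in finding suitable sets to contract.

By Theorem~\ref{thm:grid}, there is a function $g:\NN\to\NN$ such that every graph of treewidth at least $g(w)$ has a subgraph of maximum degree at most three and treewidth at least $w$. We fix such a function.

A \emph{fan} in a graph $G$ is a pair $(D,K)$ of disjoint sets of vertices such that $D$ is connected and every vertex of $K$ has a neighbor in $D$. A family $\mc F$ of fans is \emph{disjoint} if the sets $D\cup K$ for $(D,K)\in\mc F$ are pairwise disjoint. In that case, $G/\mc F$ denotes the graph obtained by contracting each $D\cup K$ to a vertex.

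\begin{lemma}\label{lem:trim}
Let $\mc F$ be a disjoint family of fans in $G$ with $\tw(G/\mc F)\ge g(w)$. Then $G$ has an induced subgraph $X$ such that $\tw(X)\ge w$ and $|V(X)\cap K|\le3$ for all $(D,K)\in\mc F$.
\end{lemma}

\begin{proof}
Let $F$ be a subgraph of $G/\mc F$ of maximum degree at most three and treewidth at least $w$. For each edge of $F$, mark one edge of $G$ that gives rise to it. Obtain $X$ from $G$ by deleting, for each $(D,K)\in\mc F$, the vertices of $K$ that are not ends of marked edges. At most three vertices of $K$ survive, and together with $D$ they form a connected set. All marked edges survive as well. Hence $F$ is a minor of $X$.
\end{proof}

The next lemma is the core of the section. The earliest few members of $S_r(v)$ may be shared by very many vertices $v$, and we leave them alone. The remaining members lie in sets of bounded overlap, and these can be trimmed. A related distinction between vertices of high and low degree is used for defective colorings in \cite{OOW}.

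\begin{lemma}\label{lem:sparsify}
For all $c,m,r,s,w\in\NN$ there exists $w_0\in\NN$ with the following property. Let $G$ be a graph with $\tw(G)\ge w_0$, and let $\prec$ be a linear order on $V(G)$ such that:
\begin{enumerate}[{\rm(a)}]
\item $|W_{4r}(v)|\le c$ for every vertex $v$; and
\item every set of $s$ vertices is contained in $S_r(v)$ for at most $m$ vertices $v$.
\end{enumerate}
Then $G$ has an induced subgraph $X$ with $\tw(X)\ge w$ and $\wid_r(X)\le s+2$.
\end{lemma}

\begin{proof}
Let $\ell=c2^cm$. Put $w_\ell=w$, and put $w_{i-1}=(cr+1)(g(w_i)+1)$ for $i=\ell,\ldots,1$. This defines $w_0$.

Let $U$ be the set of all vertices $v$ with $|S_r(v)|\ge s$. For $v\in U$, let $A(v)$ consist of the first $s$ members of $S_r(v)$, let $a(v)$ be the last member of $A(v)$, and let
\[K(v)=\{u\in S_r(v):u\succeq a(v)\}.\]
Thus exactly $s-1$ members of $S_r(v)$ lie outside $K(v)$. Let $Q(v)$ be the union of the vertex sets of all $r$-witnesses from $v$ to members of $K(v)$. Then $a(v)$ is the first vertex of $Q(v)$, and every two vertices of $Q(v)$ are at distance at most $2r$ in $G[Q(v)]$.

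\claim{\label{cl:colors}There is a partition of $U$ into sets $U_1,\ldots,U_\ell$, possibly empty, such that for each $i\in[\ell]$, the sets $Q(v)$ with $v\in U_i$ are pairwise disjoint.}

Let $v\in U$ and $u\in A(v)$. Two $r$-witnesses from $v$, one to $a(v)$ and one to $u$, together form a walk of length at most $2r$ from $a(v)$ to $u$ with no vertex before $u$. Hence $A(v)\subseteq W_{4r}(a(v))$. So once $a(v)$ is given, there are at most $2^c$ possibilities for $A(v)$ by (a), and then at most $m$ possibilities for $v$ by (b). We may therefore choose $\psi:U\to[2^cm]$ such that $v$ is determined by the pair $(a(v),\psi(v))$.

Let $\varphi:V(G)\to[c]$ be given by Observation~\ref{obs:orders}(b) for the sets $W_{4r}(v)$. Partition $U$ according to the value of $(\varphi(a(v)),\psi(v))$. Suppose that $v,v'$ are in the same part and $Q(v)\cap Q(v')\ne\varnothing$, say with $a(v)\preceq a(v')$. There is a path of length at most $4r$ from $a(v')$ to $a(v)$ inside $Q(v)\cup Q(v')$, and none of its vertices comes before $a(v)$. So $a(v)\in W_{4r}(a(v'))$. These two vertices have the same value under $\varphi$, and so they are equal. Since $\psi(v)=\psi(v')$, we get $v=v'$, which establishes \eqref{cl:colors}.
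\medskip

We now construct induced subgraphs $G=X_0\supseteq X_1\supseteq\cdots\supseteq X_\ell$ with $\tw(X_i)\ge w_i$. Suppose that $X_{i-1}$ has been constructed. For each $v\in U_i\cap V(X_{i-1})$, let
\[K'(v)=K(v)\cap S_r^{X_{i-1}}(v).\]
Choose one $r$-witness in $X_{i-1}$ from $v$ to each member of $K'(v)$, and let $D(v)$ consist of $v$ and the internal vertices of these paths. The vertices of $K'(v)$ come before $v$ and those of $D(v)$ do not, so $(D(v),K'(v))$ is a fan in $X_{i-1}$. It lies in $Q(v)$, and it has at most $cr+1$ vertices because $|K'(v)|\le c$.

By \eqref{cl:colors}, these fans form a disjoint family $\mc F$. Undoing the contractions in each bag of a tree decomposition shows that
\[\tw(X_{i-1})+1\le(cr+1)\bigl(\tw(X_{i-1}/\mc F)+1\bigr),\]
and so $\tw(X_{i-1}/\mc F)\ge g(w_i)$. By Lemma~\ref{lem:trim}, there is an induced subgraph $X_i$ of $X_{i-1}$ with $\tw(X_i)\ge w_i$ that contains at most three vertices of each $K'(v)$.

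Let $X=X_\ell$ and $v\in V(X)$. If $v\notin U$, then $|S_r^X(v)|\le s-1$. If $v\in U_i$, then $S_r^X(v)\cap K(v)\subseteq K'(v)\cap V(X_i)$, and so $|S^X_r(v)|\le(s-1)+3$. Hence $\wid_r(X)\le s+2$.
\end{proof}

In thin graphs, condition (b) holds with a value of $s$ that is independent of $r$.

\begin{lemma}\label{lem:shared}
Let $G$ be a $(\sigma,t)$-thin graph with a linear order in which $|W_{2r}(v)|\le c$ for all $v$. Then every set $A$ of $t^{\sigma-1}$ vertices is contained in $S_r(v)$ for fewer than $c\sigma$ vertices $v$.
\end{lemma}

\begin{proof}
Suppose otherwise, and take $\varphi$ from Observation~\ref{obs:orders}(b) for the sets $W_{2r}(v)$. There are vertices $v_1\prec\cdots\prec v_\sigma$ with the same value under $\varphi$ such that $A\subseteq S_r(v_i)$ for all $i$. Choose an $r$-witness from $v_i$ to each member of $A$, and let $D_i$ consist of $v_i$ and the internal vertices of these paths. Then $(D_i,A)$ is a fan, $v_i$ is the first vertex of $D_i$, and every vertex of $D_i$ is at distance at most $r-1$ from $v_i$ in $G[D_i]$.

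If $D_i$ and $D_j$ touch for some $i<j$, then $v_i\in W_{2r}(v_j)$, contrary to the choice of $\varphi$. So $D_1,\ldots,D_\sigma$ are pairwise anticomplete. By Theorem~\ref{thm:ramsey}, $A$ contains a stable set of size $\sigma$. Together with $D_1,\ldots,D_\sigma$, it gives $K_{\sigma,\sigma}$ as an induced minor, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step1}]
By Theorem~\ref{thm:wcol}, there exists $c$ such that every graph in $\mc G$ has an order with $|W_{4r}(v)|\le c$ for all $v$. By Lemma~\ref{lem:shared}, this order satisfies the hypotheses of Lemma~\ref{lem:sparsify} with $s=t^{\sigma-1}$ and $m=c\sigma$. Apply that lemma for every $w$.
\end{proof}

Theorems~\ref{thm:local} and \ref{thm:cocks} are now proved. A second use of Lemma~\ref{lem:sparsify} gives the result on degeneracy.

\begin{proof}[Proof of Theorem~\ref{thm:degenerate}]
By Theorem~\ref{thm:local} with $r=4$ and Observation~\ref{obs:orders}(a), there exists $c$ such that $\mc G$ contains graphs of arbitrarily large treewidth having an order with $|W_4(v)|\le c$ for all $v$. Every set of $s$ vertices has fewer than $m$ common neighbors, and so it is contained in $S_1(v)$ for fewer than $m$ vertices $v$. Now apply Lemma~\ref{lem:sparsify} with $r=1$.
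\end{proof}

\section{Hubs in complete minor models}\label{sec:hubs}

In this section we prove Theorem~\ref{thm:step2}. The idea is that a large model in which every vertex sees few of the sets allows us to trim a whole star forest, and this can happen only a bounded number of times.

\begin{proof}[Proof of Theorem~\ref{thm:step2}]
We first handle one value of $d$.

\claim{\label{cl:oned}For every $d\in\NN$, every exceptional class $\mc H$ has a $d$-centered exceptional subclass.}

By Theorem~\ref{thm:wcol} with $r=1$, the graphs in $\mc H$ have bounded degeneracy, so each is a union of boundedly many forests. Every forest is a union of two star forests. Hence there exists $c$ such that every graph in $\mc H$ is a union of $c$ star forests.

For $0\le i\le c$, let $\mc H_i$ consist of the graphs in $\mc H$ that are the union of $c-i$ star forests and a subgraph of maximum degree at most $3i$. These classes are hereditary, $\mc H_0=\mc H$, and $\mc H_c$ has bounded treewidth by Theorem~\ref{thm:inducedwall}. So there exist $i<c$ and $w\in\NN$ such that $\mc H_i$ has unbounded treewidth while every graph in $\mc H_{i+1}$ has treewidth less than $w$. We show that $\mc H_i$ is $d$-centered, with $N=d(g(w)+1)$.

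Suppose that some $G\in\mc H_i$ has a $K_N$-model $B_1,\ldots,B_N$ in which no vertex of any set has neighbors in $d$ of the other sets. We may assume that $V(G)=B_1\cup\cdots\cup B_N$. Take one of the $c-i$ star forests of $G$, and regard each of its stars as a fan $(D,K)$, where $D$ consists of the center and $K$ of the leaves. This gives a disjoint family $\mc F$, and each star meets at most $d$ of the sets $B_j$.

The images of $B_1,\ldots,B_N$ in $G/\mc F$ are connected and pairwise touch, and no vertex belongs to more than $d$ of them. By the Helly property for subtrees, every tree decomposition of $G/\mc F$ has a bag that meets all of these images. Thus $\tw(G/\mc F)\ge N/d-1=g(w)$. By Lemma~\ref{lem:trim}, $G$ has an induced subgraph $X$ with $\tw(X)\ge w$ in which the chosen star forest has maximum degree at most three. Then $X\in\mc H_{i+1}$, contrary to the choice of $w$. This establishes \eqref{cl:oned}.
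\medskip

Let $\mc G$ be exceptional. By \eqref{cl:oned}, there are exceptional classes $\mc G\supseteq\mc G_1\supseteq\mc G_2\supseteq\cdots$ such that each $\mc G_d$ is $d$-centered. Choose $G_j\in\mc G_j$ with $\tw(G_j)\ge j$ for every $j\in\NN$. The induced subgraphs of $G_1,G_2,\ldots$ form an exceptional subclass $\mc G'$ of $\mc G$. For each $d$, only finitely many members of $\mc G'$ lie outside $\mc G_d$, and these have no $K_N$-model once $N$ is large. Hence $\mc G'$ is centered.
\end{proof}

We record the two consequences of being centered that are needed later. A sequence $B_1,\ldots,B_n$ of pairwise disjoint sets of vertices is a \emph{cascade} if, for every $i\in[n]$, some vertex of $B_i$ has a neighbor in each of $B_{i+1},\ldots,B_n$. Every subsequence of a cascade is a cascade.

\begin{lemma}\label{lem:cascade}
Let $\mc G$ be a centered class of $K_t$-free graphs, and let $n,p,q\in\NN$. If $N$ is sufficiently large, then every $K_N$-model $\mc B$ in a graph from $\mc G$ has the following properties.
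\begin{enumerate}[{\rm(a)}]
\item For every linear order on $\mc B$, some $n$ members of $\mc B$, listed in increasing or in decreasing order, form a cascade.
\item There are $q$ members of $\mc B$, and a stable set of $p$ vertices disjoint from them, such that each of the $p$ vertices has a neighbor in each of the $q$ sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Every sufficiently large model contains a cascade of any prescribed length. Indeed, take a vertex of one set with neighbors in many other sets, put its set first, and apply induction to those other sets.

For (a), start with a cascade of length $n^2$ and apply the Erd\H os--Szekeres theorem on monotone subsequences. For (b), start with a cascade of length $t^{p-1}+q$ and keep its last $q$ sets. Each earlier set has a vertex with neighbors in all of these, and by Theorem~\ref{thm:ramsey}, some $p$ of those vertices form a stable set.
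\end{proof}

\section{Parallel paths}\label{sec:wheel}

Only Theorem~\ref{thm:step3} is left. We first find many parallel paths that pairwise touch, then make them touch in many separate intervals, and finally apply Lemma~\ref{lem:cascade} in each interval.

\subsection{Minimal linkages}
The following holds in all graphs. Its proof uses the familiar fact that minimum separators form a lattice \cite{escalante}.

\begin{lemma}\label{lem:parallel}
Let $G$ be a graph and let $A,B\subseteq V(G)$. If $G$ has $n$ pairwise disjoint $A$--$B$ paths, then it has $n$ parallel $A$--$B$ paths.
\end{lemma}

\begin{proof}
Choose disjoint $A$--$B$ paths $L_1,\ldots,L_n$ with as few vertices as possible in total, and delete all other vertices of $G$. The paths are induced. Write $L_i(1),\ldots,L_i(q_i)$ for the vertices of $L_i$ in order, where $L_i(1)\in A$ and $L_i(q_i)\in B$.

Call $z\in[q_1]\times\cdots\times[q_n]$ a \emph{cut} if there is no edge $L_i(a)L_j(b)$ with $a<z_i$ and $b>z_j$. We say that $z$ \emph{uses} the vertices $L_i(z_i)$. The vectors $(1,\ldots,1)$ and $(q_1,\ldots,q_n)$ are cuts. It follows directly from the definition that the coordinatewise maximum $y\vee z$ and minimum $y\wedge z$ of two cuts are cuts.

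\claim{\label{cl:used}Every vertex is used by some cut.}

Let $v\in V(G)$. By minimality and Menger's theorem, some set of at most $n$ vertices contains $v$ and meets every $A$--$B$ path. This set consists of exactly one vertex $L_i(z_i)$ from each $L_i$. An edge $L_i(a)L_j(b)$ with $a<z_i$ and $b>z_j$ would give an $A$--$B$ path avoiding it. So $z$ is a cut, as required for \eqref{cl:used}.
\medskip

Let $z^1<\cdots<z^m$ be a maximal chain of cuts in the coordinatewise order. It starts at $(1,\ldots,1)$ and ends at $(q_1,\ldots,q_n)$. Every vertex is used by a cut in this chain. For otherwise there are $i,b,x$ with $z_i^x<b<z_i^{x+1}$. By \eqref{cl:used} there is a cut $y$ with $y_i=b$, and then $(y\vee z^x)\wedge z^{x+1}$ is a cut strictly between $z^x$ and $z^{x+1}$.

Let $I(v)$ be the union of the intervals $[x-1,x]$ over all $x$ for which $z^x$ uses $v$. Along each $L_i$, these intervals cover $[0,m]$ in the required way. Suppose that $u=L_i(a)$ and $v=L_j(b)$ have disjoint intervals, with $I(u)$ on the left, and let $x-1$ be the right end of $I(u)$. Then $a<z_i^x$ and $b>z_j^x$, so $u$ and $v$ are nonadjacent. Hence $I$ is a schedule.
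\end{proof}

\subsection{Cables}
A \emph{cable} is a family of parallel paths that pairwise touch. Every subfamily of a cable is a cable, with the same schedule. The next proof adapts an argument from \cite{tw18} and \cite[Section~6]{hajebi}.

\begin{lemma}\label{lem:cable}
Let $\mc G$ be a centered exceptional class. For every $N\in\NN$, some graph in $\mc G$ contains a cable of $N$ paths.
\end{lemma}

\begin{proof}
Suppose that this fails for $N$, and let the graphs in $\mc G$ be $(\sigma,t)$-thin. Apply Lemma~\ref{lem:parallel}, and then apply Theorem~\ref{thm:ramsey} to the graph that records which paths touch. This gives:

\claim{\label{cl:menger}For every $\mu\in\NN$, if a graph in $\mc G$ has $N^{\mu-1}$ pairwise disjoint $A$--$B$ paths, then it has $\mu$ pairwise anticomplete $A$--$B$ paths.}

Let $K_p^*$ be obtained from $K_p$ by subdividing every edge once. In any order of a graph that has $K_p^*$ as a subgraph, the last branch vertex $v$ satisfies $|W_2(v)|\ge p$. Indeed, $W_2(v)$ contains $v$, and it contains the earliest vertex of each subdivided edge at $v$. By Theorem~\ref{thm:wcol}, we may therefore fix $p\ge2$ such that no $(\sigma,3)$-thin graph has $K_p^*$ as a subgraph.

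Let $\rho=\binom p2$. By the K\H ov\'ari--S\'os--Tur\'an theorem \cite{KST}, we may fix $\mu$ such that every bipartite graph with two sides of size $\mu$ and no $K_{\sigma,\sigma}$ subgraph has fewer than $\mu^2/\rho^2$ edges.

By Theorem~\ref{thm:inducedwall}, the graphs in $\mc G$ have arbitrarily large complete minors. So by Lemma~\ref{lem:cascade}(b), some $G\in\mc G$ has a stable set $\{v_1,\ldots,v_p\}$ and $\rho N^{\mu-1}$ pairwise disjoint connected sets avoiding it, each containing a neighbor of every $v_a$. Divide these sets into $\rho$ groups of size $N^{\mu-1}$, one for each pair $e=\{a,b\}\subseteq[p]$. Each set in the group of $e$ contains a path from a neighbor of $v_a$ to a neighbor of $v_b$. By \eqref{cl:menger}, the union of that group contains a family $\mc P_e$ of $\mu$ pairwise anticomplete such paths.

For distinct pairs $e,f$, consider the bipartite graph that records which members of $\mc P_e$ touch which members of $\mc P_f$. It has no $K_{\sigma,\sigma}$ subgraph, since $G$ is $(\sigma,t)$-thin. So if each $P_e\in\mc P_e$ is chosen uniformly and independently at random, the expected number of touching pairs is less than one. Fix a choice in which the paths $P_e$ are pairwise anticomplete.

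Contract each $P_e$ to a vertex, and delete all other vertices except $v_1,\ldots,v_p$. The result is a bipartite induced minor of $G$, and so it is $(\sigma,3)$-thin. But it has $K_p^*$ as a subgraph, a contradiction.
\end{proof}

\begin{lemma}\label{lem:windows}
Let $\mc G$ be a centered exceptional class and let $m,M\in\NN$. Then some graph in $\mc G$ contains a cable $\mc L$ of $m$ paths with a schedule $I$, for which there are pairwise disjoint intervals $J_1,\ldots,J_M$, numbered from left to right, with the following property. For each $x\in[M]$, there is a subpath $L^x$ of each $L\in\mc L$ such that:
\begin{itemize}
\item $I(v)\subseteq J_x$ for every vertex $v$ of $L^x$; and
\item the paths $L^x$ for $L\in\mc L$ pairwise touch.
\end{itemize}
\end{lemma}

\begin{proof}
Let the graphs in $\mc G$ be $(\sigma,t)$-thin. Put $\beta=6M+1$ and $p=\sigma\beta$, and let $q$ be large in terms of $m,M,\sigma,t$. By Lemmas~\ref{lem:cable} and \ref{lem:cascade}(b), some $G\in\mc G$ contains a cable of $q$ paths and a stable set $Z$ of $p$ vertices outside these paths, each with a neighbor in every path. Fix a schedule $I$ for the cable, and traverse the paths from left to right.

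On each path, choose one neighbor of each vertex of $Z$. Order $Z$ by the positions of the chosen neighbors, breaking ties arbitrarily. At least $q/p!$ paths yield the same order $v_1,\ldots,v_p$, and we discard the others. For a remaining path $L$ and $b\in[\beta]$, let $L[b]$ be the subpath from the chosen neighbor of $v_{(b-1)\sigma+1}$ to the chosen neighbor of $v_{b\sigma}$.

\claim{\label{cl:blocks}There is a family $\mc L$ of $m$ remaining paths such that, for every $b\in[\beta]$, the paths $L[b]$ for $L\in\mc L$ pairwise touch and have at least two vertices each.}

Each $L[b]$ contains a neighbor of every one of $v_{(b-1)\sigma+1},\ldots,v_{b\sigma}$. Since $K_{\sigma,\sigma}$ is not an induced minor of $G$, for fixed $b$ no $\sigma$ of the paths $L[b]$ are pairwise anticomplete. Applying Ramsey's theorem $\beta$ times, and using that $q$ is large, we find $m+\beta t$ paths whose subpaths $L[b]$ pairwise touch for every $b$. For each $b$, fewer than $t$ of these subpaths are single vertices, because $G$ is $K_t$-free. Discarding the corresponding paths gives \eqref{cl:blocks}.
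\medskip

For $L\in\mc L$, let $I(L,b)$ be the union of the intervals of the vertices of $L[b]$; this is a closed interval. For fixed $b$, these intervals pairwise intersect by \eqref{cl:blocks}, so they have a common point $\tau_b$.

The subpaths $L[1],\ldots,L[\beta]$ occur in this order along $L$, and consecutive ones share at most an end. Each has at least one edge, so some vertex of $L$ lies strictly between $L[b]$ and $L[b+3]$ whenever $b\le\beta-3$. The interval of that vertex has positive length, and so $I(L,b)$ lies strictly to the left of $I(L,b+3)$. It follows that
\[I(L,b)\subseteq(\tau_{b-3},\tau_{b+3})\qquad\text{for all $L\in\mc L$ and $4\le b\le\beta-3$.}\]
Now $J_x=(\tau_{6x-5},\tau_{6x+1})$ and $L^x=L[6x-2]$ have the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:step3}}
Let $\mc G$ be a centered exceptional class, let $n\in\NN$, and let $M=2^{n+1}$. Put $m_M=n$. For $x=M,\ldots,1$, choose $m_{x-1}$ so large that Lemma~\ref{lem:cascade}(a) yields a cascade of length $m_x$ in every $K_{m_{x-1}}$-model in a graph from $\mc G$.

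Apply Lemma~\ref{lem:windows} with $m=m_0$ to obtain $G\in\mc G$, a cable $\mc L_0$, a schedule $I$, intervals $J_1,\ldots,J_M$ and subpaths $L^x$. Fix a linear order on $\mc L_0$. For every $x$ and every $\mc L\subseteq\mc L_0$, the sets $V(L^x)$ for $L\in\mc L$ form a $K_{|\mc L|}$-model. We may therefore choose families
\[\mc L_0\supseteq\mc L_1\supseteq\cdots\supseteq\mc L_M,\qquad|\mc L_x|=m_x,\]
such that for each $x\in[M]$, the sets $V(L^x)$ for $L\in\mc L_x$ form a cascade when listed in increasing or in decreasing order.

The same direction occurs for at least $2^n$ values of $x$. List $\mc L_M$ in that direction as $L_1,\ldots,L_n$. Keep $2^n-1$ of the corresponding intervals, and renumber them, together with their subpaths, from left to right. Then $V(L_1^x),\ldots,V(L_n^x)$ is a cascade for every $x\in[2^n-1]$.

Let $W$ be the subgraph of $G$ induced by $V(L_1)\cup\cdots\cup V(L_n)$. Then $W\in\mc G$, and $L_1,\ldots,L_n$ are parallel in $W$ with schedule $I$. Given $i\in[n]$ and an odd multiple $x<2^n$ of $2^{n-i}$, some vertex $w_i$ of $L_i^x$ has a neighbor $w_j$ in $L_j^x$ for every $j>i$. The intervals of all these vertices lie in $J_x$. Hence $W$ is an $n$-layered wheel. \qed

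\end{document}
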